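\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Bergman kernels and the boundary of the contact set]{Bergman kernels and the boundary of the contact set for ample line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a metric on an ample line bundle $L$, with curvature of arbitrary sign. Berman proved that the normalized Bergman measures of $L^k$ converge in total variation to the equilibrium measure. We determine the leading term of the error for every $\phi$ of class $C^4$: it is $k^{-1/2}/(\sqrt2\,\pi)$ times the perimeter of the contact set, which is shown to be finite. No assumption is made on the free boundary or on the degeneracy of the curvature. For metrics of class $C^{2+\alpha}$ we obtain the rate $k^{-\alpha/(2+\alpha)}$, whose exponent is optimal. We also prove, in all dimensions, that the Bergman kernel has the error-function scaling limit at every boundary point where the curvature is positive and the contact set has a tangent half-space.
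\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$ with a volume form $dV$, and let $L$ be an ample line bundle with a metric $\phi$ of class at least $C^2$. The curvature $\theta=dd^c\phi$ may have any sign. Write $K_k$ for the Bergman kernel of $H^0(X,L^k)$ and $B_k(x)=K_k(x,x)e^{-k\phi(x)}$ for the Bergman function. The \emph{equilibrium metric} $\phi_e$ is the largest plurisubharmonic (psh) metric below $\phi$, and $D=\{\phi_e=\phi\}$ is the \emph{contact set}. The main theorem of \cite{B1} says that the measures
\[
\beta_k:=k^{-n}B_k\,dV,\qquad \mu:=1_D\,\theta^n/n!
\]
satisfy $\|\beta_k-\mu\|\to0$ in total variation.

Our purpose is to find the size and the location of the error. On the open set $X(0)=\{\theta>0\}$ the form $\theta$ defines a K\"ahler metric $g$. We show that, for every $\phi$ of class $C^4$, the set $D$ has finite perimeter $\operatorname{Per}_g(D)$ in $(X(0),g)$, and that
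\begin{equation}\label{main}
\|\beta_k-\mu\|=\frac{\operatorname{Per}_g(D)}{\sqrt2\,\pi}\,k^{-1/2}+o(k^{-1/2}).
\end{equation}
More precisely, the positive and the negative parts of $\sqrt k(\beta_k-\mu)$ both converge weakly to $1/(2\sqrt2\,\pi)$ times the perimeter measure (Theorem \ref{thm:main}). The boundary of $D$ may be singular, and the curvature may degenerate on $D$ in an arbitrary way.

Four derivatives is the correct threshold for the rate $k^{-1/2}$. For $\phi$ of class $C^{2+\alpha}$ with $0<\alpha\le2$ we prove
\[
\|\beta_k-\mu\|\le Ck^{-\alpha/(2+\alpha)}
\]
(Theorem \ref{thm:rate}), and the exponent cannot be improved for any $\alpha$ (Section \ref{sec:ex}).

The constant in \eqref{main} comes from a local law. Let $\phi$ be merely $C^2$, and let $D$ have a tangent half-space at a point of $X(0)$. In normalized coordinates the rescaled kernel then converges to
\[
\tfrac12\erfc\Big(\frac{\zeta_1+\bar\eta_1}{\sqrt2}\Big)e^{\zeta\cdot\bar\eta}
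\]
(Theorem \ref{thm:edge}). All three results carry over to sections vanishing along a divisor and to weighted polynomials in $\C^n$ (Section \ref{sec:div}).

The main new tool is the \emph{contact time} $\tau(x)$. This is the first $t$ at which $x$ belongs to the contact set of $\phi+t\phi_+$, for a fixed positively curved metric $\phi_+$. We prove that $\tau$ is semiconvex (Theorem \ref{thm:sc}). Since $D=\{\tau\le0\}$, this takes the place of a regularity theory for the free boundary.

\subsection{Comparison with previous results}

The theorem of \cite{B1} was extended to big line bundles in \cite{B2}, and weak convergence holds for very general measures \cite{BBW}. Quantitative estimates for $B_k$ with positively curved metrics are given in \cite{DMN1,DMN2}. We know of no earlier rate in total variation for a general smooth metric. In one variable, the mass of $B_k$ outside $D$ was computed for quadratic weights by Lee and Riser \cite{LR}.

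In one variable the error-function law is due to Hedenmalm and Wennman \cite{HW}, and to Cronvall and Wennman \cite{CW} for droplets with several components. Both papers assume real-analytic data. For partial Bergman kernels it was obtained under a circle symmetry in \cite{RS,ZZ}. In higher dimension the edge behaviour was left open in \cite{B3}. Molag \cite{Mo} conjectured the error-function law for $C^2$ strictly psh weights on $\C^n$ with smooth droplet, and proved it for rotation invariant weights and for sums of planar weights. Theorem \ref{thm:edge} and Proposition \ref{prop:div} prove this conjecture, with the normal direction taken in coordinates where the complex Hessian is the identity.

Several ideas are borrowed. The use of flows on the total space of $L^*$ comes from \cite{B1}, where it is credited to Demailly and adapts an argument of Bedford and Taylor \cite{BT}. The compactness and Paley--Wiener step in Theorem \ref{thm:edge} follows \cite{AKM,CW}, while the construction of global sections there is different. Lemma \ref{lem:bulk} uses Tian's peak sections \cite{Ti}. For the classical obstacle problem, finiteness of the measure of the free boundary is due to Caffarelli \cite{Ca}, and a Lipschitz contact time appears in work of Monneau \cite{Mn}.

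\subsection{Further generalizations}

We do not treat line bundles that are big but not ample, and we obtain no rate for the remainder in \eqref{main}. We also do not describe the scaling limits at singular boundary points. The proof shows that such points do not contribute to \eqref{main}.

\subsection{General notation}

Metrics are written additively, so that $|f|^2_{k\phi}=|f|^2e^{-k\phi}$ and $\|f\|^2=\int_X|f|^2_{k\phi}\,dV$. The form $dV$ need only be $C^2$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $g=\theta(\cdot,J\cdot)$. Thus $\phi=|z|^2$ gives $g=|dz|^2/\pi$, and $\theta^n/n!$ is the volume form of $g$. We fix a smooth metric $\phi_+$ on $L$ with $\omega:=dd^c\phi_+>0$. The class $C^{2+\alpha}$ means $C^{2,\alpha}$ if $\alpha\le1$, and $C^{3,\alpha-1}$ if $1<\alpha\le2$. The letters $c,C$ denote positive constants independent of $k$ and of the point of $X$. We use a fixed finite atlas, in which every point lies well inside some chart.

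\section{Equilibrium measures and contact times}

We use the following facts, valid for every $C^2$ metric on an ample line bundle \cite[Theorem 2.3, Corollary 3.4, Lemma 3.2]{B1}; for the regularity see also \cite{CZ}:
\begin{gather}
\phi_e\in C^{1,1},\qquad (dd^c\phi_e)^n=1_D\,\theta^n,\qquad \int_D\theta^n=\int_X\omega^n,\label{F1}\\
B_k\le Ck^ne^{-k(\phi-\phi_e)}.\label{F2}
\end{gather}

For $t\ge-1/2$, let $\mathcal U_t$ be the set of functions $v:X\to[0,\infty]$ such that $\phi+t\phi_+-v$ is locally psh. We write this condition as $dd^cv\le\theta+t\omega$. The least element of $\mathcal U_t$ is
\[
u_t=(1+t)\big(\phi^t-(\phi^t)_e\big),\qquad \phi^t:=\frac{\phi+t\phi_+}{1+t},
\]
and it depends continuously on $t$ in the sup norm. The sets $D_t=\{u_t=0\}$ increase with $t$, they equal $X$ for large $t$, and $D_0=D$. Define
\[
\tau(x):=\min\{t\ge-1/2:\ x\in D_t\}.
\]
Then $D_t=\{\tau\le t\}$, and
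\begin{equation}\label{test}
v\in\mathcal U_t,\quad v(x)=0\quad\Longrightarrow\quad\tau(x)\le t .
\end{equation}
At points of $D_t$ the function $\phi+t\phi_+$ touches a psh function from above. Hence
\begin{equation}\label{lower}
\theta\ge-\tau\omega\quad\text{on }X.
\end{equation}

\begin{lem}\label{lem:mass}
For all $t>0$ we have $\int_{\{|\tau|\le t\}}|\theta^n|\le Ct$.
\end{lem}

\begin{proof}
We may assume $t\le1/4$. The set in question lies in $D_t\setminus D_{-2t}$. On $D_t$ we have $|\theta^n|\le(\theta+t\omega)^n+Ct\,\omega^n$, and on $D_{-2t}$ we have $\theta+t\omega\ge\theta-2t\omega\ge0$. So \eqref{F1}, applied to $\phi^t$ and $\phi^{-2t}$, gives
\[
\int_{D_t\setminus D_{-2t}}(\theta+t\omega)^n\le\big((1+t)^n-(1-2t)^n\big)\int_X\omega^n.\qedhere
\]
\end{proof}

\subsection{Semiconvexity of the contact time}

Put $\varphi=\phi-\phi_+$. In this subsection the constants depend on $\phi$ only through a bound for $\|\varphi\|_{C^2}$. Let $p:Y\to X$ be the total space of $L^*$, and let $\Lambda=|w|^2e^{\phi_+(z)}$ be the squared norm on $Y$. Then $\omega_Y=p^*\omega+dd^c\Lambda$ is a K\"ahler form. Fix $R\ge3e^{2\osc\varphi}$ and put $\Omega=\{\Lambda<R\}$. The first lemma extends \eqref{test} to functions on $\Omega$.

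\begin{lem}\label{lem:desc}
Let $t\ge-1/2$ and $\delta\ge0$. Let $v\ge0$ be continuous on $\Omega$ and satisfy
\[
dd^cv\le p^*(\theta+t\omega)+\delta\,\omega_Y .
\]
If $v(y_0)=0$ and $0<\Lambda(y_0)\le2$, then $\tau(p(y_0))\le t+C\delta$.
\end{lem}

\begin{proof}
Replacing $t$ by $t+\delta$, we may replace $\omega_Y$ by $dd^c\Lambda$. Put
\[
G_0=(1+t)\log\Lambda+\delta\Lambda+\varphi\circ p,\qquad b=G_0(y_0).
\]
Then $G_0-v$ is psh on $\Omega$, and $\{G_0\le b\}\subset\Omega$ by the choice of $R$. We have $\{G_0<b\}=\{\log\Lambda<-\gamma\}$, where the function $\gamma$ on $X$ solves
\[
(1+t)\gamma=\varphi-b+\delta e^{-\gamma}.
\]
Implicit differentiation bounds the first two derivatives of $\gamma$ by $C$. Since $e^{-\gamma}<R$, it follows that $(1+t)dd^c\gamma\le dd^c\varphi+C\delta\omega$.

The function $G(y)=\max_\vartheta(G_0-v)(e^{i\vartheta}y)$ is psh and circle invariant. It satisfies $G\le G_0$ and $G(y_0)=b$. Over each coordinate ball, $\{G<b\}$ is therefore a pseudoconvex complete Hartogs domain. By Hartogs' theorem $\{G<b\}=\{\log\Lambda<-\gamma'\}$ with $\phi_++\gamma'$ psh. This domain contains $\{G_0<b\}$ but not $y_0$. Hence $\gamma'\le\gamma$, with equality at $p(y_0)$. Finally,
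\[
dd^c\big[(1+t)(\gamma-\gamma')\big]\le dd^c\varphi+C\delta\omega+(1+t)\omega=\theta+(t+C\delta)\omega,
\]
and \eqref{test} applies.
\end{proof}

\begin{thm}\label{thm:sc}
Suppose that $\|\varphi\|_{C^4}\le M$, where $M\ge1$. Then $\tau$ is Lipschitz, and $\tau+CM|z|^2$ is convex in each chart. In particular $dd^c\tau\ge-CM\omega$.
\end{thm}

\begin{proof}
Fix $x_0\in X$ and a local holomorphic section $y(x)$ of $Y$ near $x_0$ with $0<\Lambda(y(x))\le2$. Off the zero section, $TY$ is generated by global holomorphic vector fields \cite[Lemma 2.2]{B1}. (This is Cartan's Theorem A on the Stein space obtained by contracting the zero section.) Choose such fields $V_1,\dots,V_n$ whose values at $y(x_0)$ project to a basis of $T_{x_0}X$. For small $h\in\C^n$, the map
\[
P_h=p\circ\exp\Big(\sum h_jV_j\Big)
\]
is holomorphic near $\overline\Omega$, and $P_0=p$. For $x$ near $x_0$ and small $a\in\C^n$, the inverse function theorem gives $h_\pm$ with
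\[
P_{h_\pm}(y(x))=x\pm a,\qquad|h_\pm|\le C|a|,\qquad|h_++h_-|\le C|a|^2 .
\]
Put $t_\pm=\tau(x\pm a)$ and $v_\pm=u_{t_\pm}\circ P_{h_\pm}$. These functions are nonnegative, they vanish at $y(x)$, and $dd^cv_\pm\le P_{h_\pm}^*(\theta+t_\pm\omega)$.

By interpolation, $\|\theta\|_{C^1}\le C\sqrt M$. Lemma \ref{lem:desc}, applied to $v_+$, thus gives $\tau(x)\le t_++C\sqrt M|a|$. So $\tau$ is Lipschitz and $|t_+-t_-|\le C\sqrt M|a|$.

Now expand $P_h^*\theta$ and $P_h^*\omega$ to second order in $h$. With $\bar t=(t_++t_-)/2$ we get
\[
dd^c\,\frac{v_++v_-}2\le p^*(\theta+\bar t\omega)+C\big(M|a|^2+|t_+-t_-|\,|a|\big)\omega_Y .
\]
Lemma \ref{lem:desc} now gives
\[
\tau(x)\le\tfrac12\big(\tau(x+a)+\tau(x-a)\big)+CM|a|^2 .
\]
Since $\tau$ is continuous and $X$ is compact, this proves the theorem.
\end{proof}

\subsection{The geometry of the contact set}\label{sec:geo}

In this subsection $\phi$ is a fixed $C^4$ metric. Choose $A$ so that $dd^c\tau\ge-A\omega$ and $\tau+A|z|^2$ is convex in each chart.

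\begin{lem}\label{lem:key}
For all $t\ge-1/2$ we have $(\tau-t)_+^2\le4Au_t$.
\end{lem}

\begin{proof}
Given $\delta>0$, let $y$ minimize $u_t-\delta\tau$. Subtracting the minimum gives an element of $\mathcal U_{t+A\delta}$ that vanishes at $y$. So $\tau(y)\le t+A\delta$, and the minimum is at least $-\delta(t+A\delta)$. Thus $u_t\ge\delta(\tau-t)-A\delta^2$. Now optimize in $\delta$.
\end{proof}

For $x\in X(0)$, let $\lambda=\lambda(x)$ be the least eigenvalue of $\theta_x$ relative to $\omega$. In a chart around $x$, let $|h|_x$ be the $g_x$-length of $h\in\C^n$, and put $E(x,r)=\{x+h:|h|_x<r\}$. Note that
\begin{equation}\label{eucl}
|h|^2\le C|h|_x^2/\lambda .
\end{equation}
The next lemma says that, at points of $D$, the metric $g$ has bounded geometry at the scale $\lambda$.

\begin{lem}\label{lem:geo}
Let $x\in D\cap X(0)$, and let $\theta'_xh$ be the derivative of $\theta$ at $x$ in the real direction $h$. Then $\pm\theta'_xh\le C\lambda^{-1}|h|_x\,\theta_x$.
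\end{lem}

\begin{proof}
By homogeneity we may take $|h|_x=c\lambda$ with $c$ small. Then $|h|^2\le C\lambda$. Put $t=\tau(x)\le0$. The function $\phi+t\phi_+-u_t$ is psh and $u_t(x)=0$. Hence the mean of $u_t$ over the circle $x+2e^{i\vartheta}h$ is at most the mean of $\phi-\phi(x)$. The odd Taylor terms have mean zero, so this is at most $C(|h|_x^2+|h|^4)\le C\lambda^2$.

By Lemma \ref{lem:key}, the mean of $(\tau-t)_+$ over the same circle is at most $C\lambda$. The function $(\tau(x+sh)-t)_++A|sh|^2$ of $s\in\C$ is nonnegative and subharmonic. Poisson's inequality therefore gives $\tau(x\pm h)\le C\lambda$. By \eqref{lower} and Taylor's formula,
\[
-C\lambda\omega\le\theta_{x\pm h}\le\theta_x\pm\theta'_xh+C\lambda\omega .
\]
Since $\lambda\omega\le\theta_x$, the lemma follows.
\end{proof}

By this lemma and \eqref{eucl}, there is $c_0>0$ such that $\frac12g_x\le g\le2g_x$ on $E(x,2c_0\lambda)$ for every $x\in D\cap X(0)$. The geodesic balls of $g$ then satisfy
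\begin{equation}\label{balls}
E(x,r/2)\subset B(x,r)\subset E(x,2r),\qquad r\le c_0\lambda(x).
\end{equation}
Define the \emph{depth} of $x\in D\cap X(0)$ by
\[
\rho(x)=\min\{c_0\lambda(x),\ \dist_g(x,X(0)\setminus D)\},
\]
and put $S_r=\{r/2<\rho\le r\}$. The set $\{\rho=0\}$ lies in $\partial D\subset\{\tau=0\}$, so it is $\mu$-null by Lemma \ref{lem:mass}.

Let $\Gamma$ be the set of points of $\partial D\cap X(0)$ that have a \emph{graph chart}. By this we mean smooth coordinates $(y,s)\in\R^{2n-1}\times\R$ on a neighbourhood in $X(0)$, in which $D=\{s\le f(y)\}$ with $f$ Lipschitz. Let $\sigma$ be the $(2n-1)$-dimensional Hausdorff measure of $g$, restricted to $\Gamma$. The following lemma shows that $\sigma$ controls all points of small depth, including those near singular or degenerate points.

\begin{lem}\label{lem:depth}
If $K\subset\Gamma$ is compact and $O$ is an open neighbourhood of $K$, then
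\[
\limsup_{r\to0}r^{-1}\mu(S_r\setminus O)\le C\sigma(\Gamma\setminus K),
\]
with $C$ independent of $K$ and $O$.
\end{lem}

\begin{proof}
By \eqref{eucl} there is a constant $C_1$ such that $A|h|^2\le\eta$ for $|h|_x\le5r$, where $\eta=\eta(x):=C_1r^2/\lambda(x)$. Fix a large number $N$, and split $S_r$ into three parts.

The part where $\lambda\le Nr$ has $\mu$-measure at most $CNr\operatorname{vol}\{0<\lambda\le Nr\}=o(r)$.

On the part where $\lambda>Nr$ and $\tau\ge-10\eta$, we have $|\tau|\le10C_1r/N$. Its measure is at most $Cr/N$, by Lemma \ref{lem:mass}.

Let $x$ belong to the remaining part $S'$, so that $\lambda(x)>Nr$ and $\tau(x)<-10\eta$. We claim that
\begin{equation}\label{area}
\sigma(B(x,10r))\ge cr^{2n-1}.
\end{equation}
Centre the chart at $x$. The function $F=\tau+A|z|^2$ is convex, and $\tau\le F\le\tau+\eta$ on $E(x,5r)$. Since $N$ is large, \eqref{balls} shows that $E(x,r/4)\subset D$ and that $\tau(y)>0$ for some $y\in E(x,3r)$.

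Let $\ell$ be an affine support function of $F$ at $y$. Then $\ell(y)>0$ and $\ell(x)<-10\eta$, so the $g_x$-gradient of $\ell$ has length at least $10\eta/(3r)$. Let $y'$ be the point at $g_x$-distance $r$ from $y$ in the direction of this gradient. For $|h|_x<r/2$ we have $\ell(y'+h)>\eta$, and hence $y'+h\notin D$. Consequently every segment from $x+h$ to $y'+h$ with $|h|_x<r/4$ meets $\partial D$ inside $E(x,5r)$. Projecting along these segments shows that $\partial D\cap E(x,5r)$ has Hausdorff measure at least $cr^{2n-1}$.

Moreover, every point $z$ of $\partial D\cap E(x,5r)$ lies in $\Gamma$. Indeed, each subgradient of $F$ at $z$, applied to the vector $z-x$, is at least $F(z)-F(x)>10\eta$. The corresponding derivative of $A|\cdot|^2$ is at most $2\eta$. Subdifferentials are upper semicontinuous, so near $z$ the Lipschitz function $\tau$ increases at a uniformly positive rate in this direction. Thus $\{\tau\le0\}$ is a Lipschitz subgraph near $z$. This proves \eqref{area}.

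In the chart, $B(x,10r)$ has Euclidean diameter $O(\sqrt r)$. So for small $r$ it misses $K$ whenever $x\in S'\setminus O$. For a fixed $z$, the set of $x\in S'$ with $z\in B(x,10r)$ lies in $B(x_1,20r)$ for any one of its points $x_1$. It therefore has measure at most $Cr^{2n}$. Integrating \eqref{area} over $S'\setminus O$ and using Fubini's theorem gives
\[
\mu(S'\setminus O)\le Cr\,\sigma(\Gamma\setminus K).
\]
Let $r\to0$, and then $N\to\infty$.
\end{proof}

\subsection{Blow-ups at points with a tangent half-space}

Here $\phi$ need only be $C^2$. Write $\zeta=(\zeta_1,\zeta')$ and $x_1=\re\zeta_1$, and put
\[
q(\zeta)=2x_1^2+|\zeta'|^2,\qquad\Psi(\zeta)=2\min(x_1,0)^2+|\zeta'|^2 .
\]

\begin{lem}\label{lem:blow}
Suppose that, in some local coordinates and frame, $\phi=q+o(|z|^2)$ and $1_D(r\,\cdot)\to1_{\{x_1<0\}}$ in $L^1_{\rm loc}$ as $r\to0$. Then $r^{-2}\phi_e(r\zeta)\to\Psi(\zeta)$ locally uniformly.
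\end{lem}

\begin{proof}
The nonnegative $C^{1,1}$ function $u=\phi-\phi_e$ vanishes at the origin. Let $U$ be a subsequential limit of $r^{-2}u(r\zeta)$. Its gradient is globally Lipschitz, and $U=0$ for $x_1\le0$. So $0\le U\le Cx_1^2$. By \eqref{F1} and the continuity of the Monge--Amp\`ere operator \cite{BT}, the psh function $\Phi=q-U$ is maximal on $\{x_1>0\}$.

Fix $h$ with $\re h_1=0$, and put
\[
\Phi'=q-\tfrac12\big(U(\cdot+h)+U(\cdot-h)\big).
\]
This function is psh, because $q-q(\cdot\pm h)$ is pluriharmonic. Also $\Phi'-\Phi\le C|h|^2$, and $\Phi'=\Phi$ on $\{x_1=0\}$. For $\delta,\epsilon\in(0,1)$ consider
\begin{align*}
W&=(1-\epsilon)\Phi'-\delta\log|1+\zeta_1|-\Phi\\
&\le C|h|^2+C\epsilon x_1^2-\epsilon|\zeta'|^2-\delta\log|1+\zeta_1|
\end{align*}
on the domain $\{x_1>0,\ |\zeta_1|<R,\ |\zeta'|<R'\}$. We have $W\le0$ where $x_1=0$. The same holds on the rest of the boundary if we take first $R$ large, then $\epsilon$ small, and then $R'$ large. By maximality, $W\le0$ inside. Letting $R'\to\infty$, $\epsilon\to0$, $R\to\infty$ and $\delta\to0$, in this order, gives $\Phi'\le\Phi$.

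Thus $U$ is convex on each hyperplane $x_1=\text{const}$. It is also bounded there, so $U=U(x_1)$. The equation $(dd^c\Phi)^n=0$ now reads $U''=4$ for $x_1>0$. Since $U(0)=U'(0)=0$, we get $\Phi=\Psi$.
\end{proof}

\section{Bergman kernel asymptotics}

Recall that $B_k(x)$ is the supremum of $|f(x)|^2_{k\phi}$ over holomorphic sections with $\|f\|=1$. By Riemann--Roch and \eqref{F1},
\begin{equation}\label{RR}
\beta_k(X)=\mu(X)+O(1/k).
\end{equation}
Define the function $m$ by $\theta^n/n!=m\,dV$. We begin with a quantitative form of the local Morse inequality of \cite{B1}.

\begin{lem}\label{lem:morse}
Let $\phi\in C^{2+\alpha}$ with $0<\alpha\le2$, and put $\epsilon=k^{-\alpha/(2+\alpha)}$. For each $C_0$ there is a constant $C$ such that, for large $k$,
\[
\theta_x\ge-C_0\epsilon\,\omega\quad\Longrightarrow\quad k^{-n}B_k(x)\le m(x)+C\epsilon .
\]
\end{lem}

\begin{proof}
Centre a chart at $x$ and write $dV=a\,dz$, where $dz$ is Lebesgue measure. Let
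\[
Q(z)=\sum\phi_{i\bar j}(x)z_i\bar z_j+C_1\epsilon|z|^2,
\]
with $C_1$ so large that $Q\geq\epsilon|z|^2$ and $C_1\ge1$. Let $l\ge\epsilon$ be the least eigenvalue of $Q$. Since $k\epsilon\to\infty$, the mean of $k\phi-\log a$ over the circle $e^{i\vartheta}z$ exceeds its value at $0$ by at most $kQ(z)+Ck|z|^{2+\alpha}$. For holomorphic $f$, subharmonicity of $\log|f|$ and Jensen's inequality on these circles give
\[
\|f\|^2\ge|f(x)|^2_{k\phi}\,a(0)\int_{|z|<r_0}e^{-kQ-Ck|z|^{2+\alpha}}dz ,
\]
with $r_0$ fixed.

Consider the Gaussian probability measure proportional to $e^{-kQ}dz$. It gives the set $\{|z|\ge r_0\}$ mass at most $C/(kl)\le\min(\frac12,C\epsilon/l)$. The expectation of $k|z|^{2+\alpha}$ is at most
\[
Ck(kl)^{-1-\alpha/2}=C(\epsilon/l)^{1+\alpha/2}\le C\epsilon/l .
\]
By Jensen's inequality again, the integral above is at least $(\pi/k)^n(\det Q)^{-1}e^{-C\epsilon/l}$. Hence
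\[
k^{-n}B_k(x)\le\frac{\det Q}{\pi^na(0)}\Big(1+\frac{C\epsilon}l\Big)\le m(x)+C\epsilon.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:rate}
Let $L$ be ample and $\phi\in C^{2+\alpha}$ with $0<\alpha\le2$. Then
\[
\|\beta_k-\mu\|\le Ck^{-\alpha/(2+\alpha)} .
\]
\end{thm}

\begin{proof}
Let $\epsilon$ be as in the lemma. We first prove the pointwise bound
\begin{equation}\label{ext}
k^{-n}B_k\le C(|m|+\epsilon)\,e^{-\tau/\epsilon}.
\end{equation}
Mollify $\phi$ at the scale $k^{-1/(2+\alpha)}$, using a partition of unity and a kernel whose moments of orders $1,2,3$ vanish. This gives a smooth metric $\phi'$ with
\[
|\phi-\phi'|\le C/k,\qquad\|\phi-\phi'\|_{C^2}\le C\epsilon,\qquad\|\phi'-\phi_+\|_{C^4}\le Ck\epsilon^2 .
\]
Let $\theta',\tau',m'$ be the objects attached to $\phi'$. Then $|m-m'|\le C\epsilon$, and $|\tau-\tau'|\le C\epsilon$ by \eqref{test}.

Fix a point $x$ and a holomorphic section $f$ of norm one. Put
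\[
b=\frac1{|m(x)|+\epsilon},\qquad H=\frac{\tau'}\epsilon-bm',\qquad F=|f|^2_{k\phi'}\,e^H .
\]
Theorem \ref{thm:sc} and the bound $\|m'\|_{C^2}\le Ck\epsilon^2$ give $dd^cH\ge-Ck\epsilon\,\omega$.

Let $y$ be a maximum point of $F$. The function $v=k^{-1}\log(F(y)/F)$ is nonnegative, vanishes at $y$, and satisfies $dd^cv\le\theta'+C\epsilon\omega$. So $\tau'(y)\le C\epsilon$, and \eqref{lower} gives $\theta_y\ge-C\epsilon\omega$. By Lemma \ref{lem:morse} and the inequality $b\epsilon\le1$,
\[
F(x)\le F(y)\le Ck^n\big(m(y)+C\epsilon\big)e^{-bm(y)}\le Ck^n/b .
\]
Since $F(x)\ge c|f(x)|^2_{k\phi}e^{\tau(x)/\epsilon}$, this proves \eqref{ext}.

Sum \eqref{ext} over the sets $\{j\epsilon<\tau\le(j+1)\epsilon\}$, $j\ge0$. By Lemma \ref{lem:mass} we get $\beta_k(X\setminus D)\le C\epsilon$. On $D$, Lemma \ref{lem:morse} gives $\beta_k\le\mu+C\epsilon\,dV$. So the positive part of $\beta_k-\mu$ has mass $O(\epsilon)$. By \eqref{RR}, so does the negative part.
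\end{proof}

\subsection{The interior of the contact set}

We use the $L^2$ estimate of H\"ormander and Demailly \cite{De} in the following form. Choose $k_0$ so that $k_0\phi_+$, together with a smooth metric on the anticanonical bundle, has curvature at least $\omega$.

\begin{lem}\label{lem:H}
Let $k>k_0$, and let $\psi\le(k-k_0)\phi+M$ be a continuous psh metric on $L^{k-k_0}$. Let $s$ be a smooth section of $L^k$. Suppose that $dd^c\psi\ge\gamma$ near the support of $\bar\partial s$, where $\gamma$ is a continuous positive form. Then there is a section $v$ such that $s-v$ is holomorphic and
\[
\|v\|^2\le Ce^M\int_X|\bar\partial s|^2_\gamma\,e^{-\psi-k_0\phi}\,dV .
\]
\end{lem}

This is the standard estimate for $(n,1)$-forms with the weight $\psi+k_0\phi_+$, which is at most $k\phi+M+C$.

On $X(0)$ put $b_k=k^{-n}B_k/m$, the density of $\beta_k$ with respect to $\theta^n/n!$.

\begin{lem}\label{lem:bulk}
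If $\phi\in C^4$, then $b_k\ge1-C/(k\rho^2)$ on $D\cap X(0)$.
\end{lem}

\begin{proof}
Fix $x$, and choose linear coordinates $\zeta$ centred at $x$ with $\phi_{i\bar j}(x)=\delta_{ij}$. Choose the frame so that the Taylor polynomial of $\phi$ of degree three has no pluriharmonic terms. By Lemma \ref{lem:geo} and \eqref{eucl},
\[
\phi=|\zeta|^2+P_3(\zeta)+O(|\zeta|^4/\lambda^2),\qquad|P_3(\zeta)|\le C|\zeta|^3/\lambda,
\]
where $P_3$ is a cubic form. Similarly $dV=a\,d\zeta$, where $\log(a/a(0))$ is a linear form of size $O(|\zeta|/\lambda)$ plus $O(|\zeta|^2/\lambda^2)$.

Let $r=c\rho(x)$, with $c$ so small that the ball $|\zeta|\le2r$ lies in the interior of $D$ and $|\phi-|\zeta|^2|\le|\zeta|^2/2$ on it. We may assume that $kr^2$ is large, since otherwise there is nothing to prove. Let $s$ be the frame of $L^k$ multiplied by a cut-off function that equals $1$ for $|\zeta|\le r$ and is supported in $|\zeta|<2r$.

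Put $w=k(\phi-|\zeta|^2)-\log(a/a(0))$. We use the inequality $e^{-w}\le1-w+w^2e^{|w|}$, where $|w|\le k|\zeta|^2/2+C$. The odd part of $w$ integrates to zero against $e^{-k|\zeta|^2}$, so
\[
\|s\|^2\le a(0)\Big(\frac\pi k\Big)^n\Big(1+\frac C{k\lambda^2}\Big).
\]
Apply Lemma \ref{lem:H} with $\psi=(k-k_0)\phi_e$ and $\gamma=(k-k_0)\theta$. This gives $\|v\|^2\le Ca(0)k^{-n}e^{-ckr^2}$. The section $v$ is holomorphic for $|\zeta|<r$, so the mean value inequality on $|\zeta|<k^{-1/2}$ gives $|v(0)|^2\le Ce^{-ckr^2}$. Therefore
\[
B_k(x)\ge\frac{|1-v(0)|^2}{(\|s\|+\|v\|)^2}\ge\frac{k^n}{\pi^na(0)}\Big(1-\frac C{kr^2}\Big).
\]
Since $m(x)=1/(\pi^na(0))$, the lemma follows.
\end{proof}

\subsection{The full Bergman kernel at the edge}

\begin{thm}\label{thm:edge}
Let $L$ be ample, $\phi\in C^2$ and $x\in X(0)$. Take coordinates centred at $x$ and a frame in which $\phi=|z|^2+o(|z|^2)$. Suppose that $1_D(r\,\cdot)\to1_{\{\re z_1<0\}}$ in $L^1_{\rm loc}$ as $r\to0$. Then, locally uniformly on $\C^n\times\C^n$,
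\[
\frac1{k^nm(x)}K_k\Big(\frac\zeta{\sqrt k},\frac\eta{\sqrt k}\Big)\longrightarrow\frac12\erfc\Big(\frac{\zeta_1+\bar\eta_1}{\sqrt2}\Big)e^{\zeta\cdot\bar\eta}.
\]
\end{thm}

\begin{proof}
Scale $dV$ so that it equals Lebesgue measure at $x$. Change the frame so that $\phi=q+o(|z|^2)$, as in Lemma \ref{lem:blow}. A section $f$ will be represented near $x$ by its rescaling $k^{-n/2}f(\zeta/\sqrt k)$.

Let $\mathcal F$ be the space of entire functions in $L^2(e^{-q})$. By the Bargmann transform, its elements are exactly the functions
\[
F(\zeta)=\int_\R e^{\xi\zeta_1}\hat F(\xi,\zeta')\,d\xi,\qquad
\|F\|^2=\sqrt{2\pi^3}\int|\hat F|^2e^{\xi^2/2-|\zeta'|^2}d\xi\,d\zeta'<\infty,
\]
with $\hat F$ holomorphic in $\zeta'$. Let $\mathcal H$ be the subspace where $\hat F=0$ for $\xi>0$. Its reproducing kernel is
\[
\frac{e^{\zeta'\cdot\bar\eta'}}{\pi^{n-1}\sqrt{2\pi^3}}\int_{-\infty}^0e^{\xi(\zeta_1+\bar\eta_1)-\xi^2/2}d\xi
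=\frac{e^{(\zeta_1+\bar\eta_1)^2/2+\zeta'\cdot\bar\eta'}}{2\pi^n}\erfc\Big(\frac{\zeta_1+\bar\eta_1}{\sqrt2}\Big).
\]
This is $\pi^{-n}=m(x)$ times the asserted limit, written in the new frame.

By \eqref{F2}, the rescaled kernels form a normal family. Fix $\eta$. The sections $s_k=k^{-n/2}K_k(\cdot,\eta/\sqrt k)$ have bounded norms, and $\langle f,s_k\rangle$ is the value at $\eta$ of the rescaling of a holomorphic section $f$. Let $S$ be a subsequential limit of the rescalings of $s_k$. It suffices to show that $S$ lies in $\mathcal H$ and represents evaluation at $\eta$ on $\mathcal H$.

\emph{Step 1: $S\in\mathcal H$.} Fatou's lemma gives $S\in\mathcal F$. By \eqref{F2} and Lemma \ref{lem:blow}, $|S|^2\le Ce^\Psi$. So $S(\cdot,\zeta')$ is bounded on the right half-plane, and it is square integrable on the imaginary axis. The functions $S(\cdot,\zeta')/(1+\delta\zeta_1)$ belong to the Hardy space of the half-plane. Letting $\delta\to0$, the Paley--Wiener theorem shows that $\hat S=0$ for $\xi>0$.

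\emph{Step 2: a local weight.} Let $P_1$ be a smooth function on $\C$ that equals
\[
C_1-\log|1+\zeta_1|+|1+\zeta_1|^{-2}\qquad\text{for }|1+\zeta_1|\ge1/2 .
\]
Put $P=P_1(\zeta_1)-|\zeta'|^2$, and choose $C_1$ and $P_1$ so that $P\ge1$ for $|\zeta|\le3$. Since $P\to-\infty$ at infinity, there is $T>3$ with $P\le-1$ for $|\zeta|\ge T-1$.

The function $P_1$ is strictly subharmonic for $x_1\ge0$, while the complex Hessian of $\Psi$ is $\operatorname{diag}(1_{\{x_1<0\}},1,\dots,1)$. Hence, for large $R$, the function $\Psi_R=\Psi+P(\cdot/R)$ satisfies
\[
dd^c\Psi_R\ge\gamma:=cR^{-2}dd^c|\zeta|^2\quad\text{on }|\zeta|<TR .
\]
Fix such an $R$. Define $\psi=\max\{(k-k_0)\phi_e,\ \Psi_R(\sqrt k\,z)\}$ for $|z|<TR/\sqrt k$, and $\psi=(k-k_0)\phi_e$ elsewhere. By Lemma \ref{lem:blow}, for large $k$ this is a continuous psh metric, and it equals $\Psi_R$ on $|\zeta|\le3R$. It also satisfies $\psi\le(k-k_0)\phi+M$ with $M=1+\sup P$. Note that $M$ does not depend on $R$.

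\emph{Step 3: the reproducing property.} Let $F\in\mathcal H$ have $\hat F$ supported in $\{\xi\le-\delta\}$ for some $\delta>0$. Such functions are dense in $\mathcal H$. By Plancherel's theorem they satisfy $\int|F|^2e^{-\Psi}<\infty$.

Let $\chi_R=\chi(\cdot/R)$, where $\chi$ equals $1$ on the unit ball and is supported in $|\zeta|<2$. Then $|\bar\partial\chi_R|_\gamma\le C$, uniformly in $R$. Apply Lemma \ref{lem:H} to the smooth section whose rescaling is $\chi_RF$. The correction $v_k$ satisfies
\[
\limsup_k\|v_k\|^2\le C\int_{|\zeta|>R}|F|^2e^{-\Psi}=:\delta_R^2 .
\]
It is holomorphic for $|\zeta|<R$. So if $R>|\eta|+1$, its rescaling at $\eta$ is at most $C_\eta\|v_k\|$ in modulus. Pair the corrected section with $s_k$ and let $k\to\infty$. This gives
\[
|F(\eta)-\langle\chi_RF,S\rangle|\le C_\eta\delta_R .
\]
Letting $R\to\infty$, we obtain $F(\eta)=\langle F,S\rangle$.
\end{proof}

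\subsection{The leading term of the error}

Recall the set $\Gamma$ and the measure $\sigma$ from Section \ref{sec:geo}. Put $\kappa=1/(2\sqrt2\,\pi)$.

\begin{thm}\label{thm:main}
Let $L$ be ample and $\phi\in C^4$. Then $\sigma$ is finite, and it is the perimeter measure of $D$ in $(X(0),g)$. Moreover
\[
\sqrt k\,(\beta_k-\mu)_+\to\kappa\sigma\qquad\text{and}\qquad\sqrt k\,(\beta_k-\mu)_-\to\kappa\sigma
\]
weakly as measures on $X$. In particular, \eqref{main} holds.
\end{thm}

\begin{proof}
Write $\nu_k^\pm=\sqrt k(\beta_k-\mu)_\pm$. Then $\nu_k^-=\sqrt k(1-b_k)_+\,\mu$, and $\nu_k^+=\sqrt k\,\beta_k$ off $D$.

\emph{Step 1: graph charts.} Let $\chi\ge0$ be continuous with compact support in a graph chart. Write $\theta^n/n!=J\,dy\,ds$ there. Let $y$ be a point where $f$ is differentiable, and let $e(y)>0$ be the $g$-inner product of $\partial_s$ with the outer unit normal at $(y,f(y))$. Then $d\sigma=J\,dy/e(y)$. By Theorem \ref{thm:edge},
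\[
b_k\big(y,f(y)+t/\sqrt k\big)\to\tfrac12\erfc\big(\sqrt{2\pi}\,e(y)\,t\big),\qquad t\in\R .
\]
The integral of the right-hand side over $t>0$ is $\kappa/e(y)$. So is the integral of one minus the right-hand side over $t<0$.

On $D\cap\operatorname{supp}\chi$ we have $\rho\ge c\,(f(y)-s)$. Lemma \ref{lem:bulk} thus gives $(1-b_k)_+\le C\min(1,t^{-2})$ for $t<0$. Dominated convergence for $t<0$, and Fatou's lemma for $t>0$, now yield
\begin{equation}\label{local}
\lim_k\int\chi\,d\nu_k^-=\kappa\int\chi\,d\sigma,\qquad\liminf_k\int\chi\,d\nu_k^+\ge\kappa\int\chi\,d\sigma .
\end{equation}
By a partition of unity, \eqref{local} holds for $\chi$ with compact support in the union of all graph charts. The masses of $\nu_k^-$ are bounded by Theorem \ref{thm:rate}. Hence $\sigma(\Gamma)<\infty$.

\emph{Step 2: the rest of $X$.} Let $K\subset\Gamma$ be compact, and let $O$ be an open neighbourhood of $K$. By Lemma \ref{lem:bulk},
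\[
\nu_k^-(X\setminus O)\le C\sum_{r=2^j,\ j\in\mathbb Z}\min\Big(\sqrt k\,r,\ \frac1{\sqrt k\,r}\Big)\,\frac{\mu(S_r\setminus O)}r .
\]
The weights $\min(\sqrt k\,r,1/(\sqrt k\,r))$ have bounded sum, and each of them tends to $0$ as $k\to\infty$. Also $S_r$ is empty for large $r$. So Lemma \ref{lem:depth} gives
\[
\limsup_k\nu_k^-(X\setminus O)\le C\sigma(\Gamma\setminus K).
\]
The right-hand side can be made arbitrarily small by the choice of $K$. Together with \eqref{local}, this proves $\nu_k^-\to\kappa\sigma$.

By \eqref{RR}, $\nu_k^+(X)\to\kappa\sigma(\Gamma)$. By \eqref{local}, every weak limit of $\nu_k^+$ dominates $\kappa\sigma$. Hence $\nu_k^+\to\kappa\sigma$.

\emph{Step 3: the perimeter.} In a graph chart the perimeter measure of $D$ is $\sigma$. The functions $\min\{1,r^{-1}\dist_g(\cdot,X(0)\setminus D)\}$ converge to $1_D$ in $L^1_{\rm loc}(X(0))$ as $r\to0$. Their gradients are bounded by $r^{-1}1_{\{0<\rho\le r\}}$ almost everywhere. By Lemma \ref{lem:depth} and the lower semicontinuity of the total variation, the perimeter of $D$ in $X(0)\setminus\overline O$ is at most $C\sigma(\Gamma\setminus K)$. Shrink $O$ to $K$, and then let $K$ exhaust $\Gamma$. It follows that the perimeter measure vanishes off $\Gamma$.
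\end{proof}

\section{Sections vanishing along a divisor}\label{sec:div}

Let $L$ be ample and let $Z\subset X$ be a hypersurface. Suppose now that $\phi$ and $dV$ are defined only on $X\setminus Z$, where they have the same regularity as before. Assume that
\[
\phi-\phi_+\to+\infty\ \text{ at }Z,\qquad\int e^{-k_1(\phi-\phi_+)}dV<\infty\ \text{ for some }k_1 .
\]
The objects $\phi_e$, $D$, $\mu$ and $K_k$ (for $k\ge k_1$) are defined as before.

\begin{prop}\label{prop:div}
Theorems \ref{thm:rate}, \ref{thm:edge} and \ref{thm:main} hold in this setting.
\end{prop}

\begin{proof}
The function $\phi_e-\phi_+$ is bounded. Taking a regularized minimum of $\phi$ and $\phi_++C$, we obtain a metric $\tilde\phi\le\phi$ on all of $X$, as regular as $\phi$. We may arrange that $\tilde\phi=\phi$ outside a neighbourhood $N$ of $Z$, and that $\tilde\phi\ge\phi_e+1$ on $\overline N$. Modify $dV$ inside $N$ to a volume form on $X$.

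Since $\phi_e\le\tilde\phi\le\phi$, the two metrics have the same envelope and the same contact set. Apply \eqref{F2} to $\tilde\phi$. It shows that, for either choice of data, the part of $\|f\|^2$ coming from $N$ is at most $Ck^ne^{-k}$ times the squared modified norm of $f$. So the two norms on $H^0(X,L^k)$ agree up to a factor $1+O(e^{-k/2})$. Hence the two Bergman measures are exponentially close in total variation, and the two weighted kernels are exponentially close away from $N$.
\end{proof}

There are two main cases.

First, let $L'$ have a smooth metric $\phi'$, and suppose that $L=L'\otimes[Z]^{-1}$ is ample. Taking $\phi=\phi'-\log|s_Z|^2$ gives the partial Bergman kernel of sections of $L'^k$ vanishing to order $k$ along $Z$, as in \cite[Section 4]{B1}. No symmetry is required.

Second, take $L=\mathcal O(1)$ on $\mathbb P^n$, with $Z$ the hyperplane at infinity and $dV$ Lebesgue measure on $\C^n$. This gives polynomials of degree at most $k$ with the weight $e^{-k\phi}$, for any $\phi$ with $\liminf_{|z|\to\infty}\phi/\log|z|^2>1$. The convention of \cite{Mo}, with degree less than $k$, is obtained by absorbing one factor $e^{-\phi}$ into $dV$.

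\section{Examples}\label{sec:ex}

\begin{example}
Let $\phi=|z|^2$ on $\C^n$. Then $D$ is the closed unit ball and $\operatorname{Per}_g(D)=2\sqrt\pi/(n-1)!$. Theorem \ref{thm:main} gives
\[
\int_{|z|>1}B_k\,dV\sim\frac{k^{n-1/2}}{(n-1)!\sqrt{2\pi}} .
\]
This agrees with the explicit formula $B_k=(k/\pi)^ne^{-k|z|^2}\sum_{j\le k}(k|z|^2)^j/j!$. The modification in Proposition \ref{prop:div} turns this into a $C^\infty$ metric on $\mathcal O(1)$ for which the error is exactly of order $k^{-1/2}$.
\end{example}

\begin{example}
Let $0<\alpha<2$ with $\alpha\ne1$. We construct a $C^{2+\alpha}$ metric on $\mathcal O(1)$ over $\mathbb P^1$ such that
\begin{equation}\label{sharp}
\|\beta_k-\mu\|\ge c\,k^{-\alpha/(2+\alpha)}(\log k)^{-4}\quad\text{for infinitely many }k .
\end{equation}
The exponent is continuous and increasing in $\alpha$. So this shows that the exponent in Theorem \ref{thm:rate} is optimal for every $\alpha\in(0,2)$, including $\alpha=1$.

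Fix a nonzero smooth function $a\ge0$ with compact support in the open unit square. For large $j$, choose disjoint squares in a bounded part of $\C$, the $j$th having side comparable to $j^{-2}$ and being tiled by small squares $Q$ of side $r_j=2^{-j}$. On such a square $Q$, with corner $z_Q$, put
\[
\theta=r_j^\alpha\,a\big((z-z_Q)/r_j\big)\,dA,
\]
where $dA$ is area measure. Add a smooth nonnegative form supported elsewhere, so that the total mass is one. Then $\theta\in C^\alpha$. By the Schauder estimates, $\theta=dd^c\phi$ with $\phi\in C^{2+\alpha}$. Since $\theta\ge0$, we have $\mu=\theta$.

Let $k=\lceil r_j^{-2-\alpha}\rceil$. We claim that $\int_Q|B_kdV-k\theta|\ge c$ for all small squares $Q$ of generation $j$, when $j$ is large. Rescale $Q$ to the unit square, and fix a smooth $\psi$ with $dd^c\psi=a\,dA$. In a suitable frame $k\phi=(1+o(1))\psi$. Hence $B_kdV=(1+o(1))Se^{-\psi}dA$, where $S$ is a sum of squared moduli of holomorphic functions. If the claim failed, a sequence of such subharmonic functions $S$ would converge in $L^1$ to $ae^\psi$. But $ae^\psi$ is nonnegative, nonzero and compactly supported, so it is not subharmonic. This proves the claim.

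There are at least $cj^{-4}r_j^{-2}$ small squares in generation $j$. Summing over them and dividing by $k$ gives \eqref{sharp}.
\end{example}

\end{document}
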